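\documentclass[reqno]{amsart}
\usepackage{enumerate,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{step}{Step}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\ep{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\mR{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\Ric{\mathrm{Ric}}
\def\dv{\mathop{\mathrm{div}}}
\let\<\langle
\let\>\rangle

\begin{document}

\title{The singular Yamabe problem on a punctured compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq 3$ and let $\La\subset M$ be finite and non-empty. We prove that $M\setminus\La$ carries a complete conformal metric of constant positive scalar curvature if and only if the Yamabe constant of $g$ is positive and $(M,\La)$ is not conformally the round sphere with one point. We assume no nondegeneracy and nothing about the Weyl tensor. To each point of $\La$ we attach a positive {\em deficit function}, which is given by the mass when $g$ is flat near that point, and we show that it holds an infinite chain of bubbles in equilibrium.
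\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a closed connected Riemannian manifold $(M,g)$ of dimension $n\geq3$, with scalar curvature $s_g$, non-negative Laplacian $\Delta_g$ and conformal Laplacian
\[
L_g:=\Delta_g+\frac{n-2}{4(n-1)}s_g .
\]
Given a closed set $\La\subset M$, the singular Yamabe problem asks for a positive solution of
\begin{equation}\label{yamabe}
L_gu=\frac{n(n-2)}{4}\,u^{\frac{n+2}{n-2}}\quad\text{on }M\setminus\La
\end{equation}
such that $u^{4/(n-2)}g$ is complete. This metric has scalar curvature $n(n-1)$. When $\La$ is a disjoint union of closed submanifolds of dimensions between $1$ and $\frac{n-2}{2}$, Mazzeo and Pacard \cite{MP96} solved the problem whenever the Yamabe constant $Y(g)$ is positive. Less is known for finite sets. On the round sphere, Schoen \cite{S88} constructed solutions with any two or more prescribed singular points, and another construction is given in \cite{MP99}. More general closed subsets of the sphere are studied in \cite{LZ}. On other manifolds, Byde \cite{By} attached ends to a {\em nondegenerate} metric of constant scalar curvature which is conformally flat near the singular points. Silva Santos \cite{SS} kept the nondegeneracy and weakened the second condition: for $n\geq6$ the Weyl tensor has to vanish at these points to order $[\frac{n-6}{2}]$. To our knowledge, the problem has remained open without these two assumptions.

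In this article we solve it for every $(M,g)$ and every finite non-empty set $\La$. A solution exists exactly when $Y(g)>0$ and $(M,\La)$ is not conformally the round sphere with one point (see Theorem~\ref{main}).

Our starting point is the article \cite{HH} by Hermann and Humbert. Refining Schoen's argument \cite{S84}, they use the size of the mass, and not only its sign, to measure how far a bubble glued to the Green function falls below the energy of the sphere. We use this deficit as a force. It acts on a single small bubble and prevents it from being a solution, but it has the right sign to balance the attraction of a much smaller bubble placed inside the first one. That bubble is balanced by a third, and so on, and the chain forms a complete end. No solution on $M$ is perturbed, so no nondegeneracy is needed. If $g$ is flat near the point, the Pohozaev invariant of the end is to leading order proportional to the mass (see Corollary~\ref{cor}). In general the mass is replaced by a positive polynomial (see Definition~\ref{def}), and the position of the first bubble is found by a degree argument.

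Chains of bubbles and their balancing conditions go back to \cite{S88}; see also \cite{ADGW}. Our treatment of points where $g$ is not flat uses ideas of Brendle \cite{Br} and of Khuri, Marques and Schoen \cite{KMS}. At points where $g$ is flat to high order we use the positive mass theorem, in the form recalled in Section~\ref{notation}.

\section{Notation}\label{notation}

We write
\[
a:=\frac{n-2}{2},\quad q:=\frac{n+2}{n-2},\quad c_n:=\frac{n-2}{4(n-1)},\quad \kappa:=\frac{n(n-2)}{4},\quad \beta:=(n-2)\omega_{n-1},
\]
where $\omega_{n-1}$ is the volume of the unit sphere $S^{n-1}$. We denote by $\delta$ the Euclidean metric and by $\Delta$ its non-negative Laplacian. The bubbles
\[
U_{\xi,\la}(x):=\Big(\frac{2\la}{\la^2+|x-\xi|^2}\Big)^{a}
\]
solve $\Delta U=\kappa U^q$. The trace-free part of a tensor $S$ is $S^\circ$. For a vector field $Z$, the endomorphism $\cD Z:=(g^{-1}\cL_Zg)^\circ$ depends only on the conformal class of $g$. Unless stated otherwise we assume:
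\begin{equation}\label{hyp}
Y(g)>0,\ \text{ and }\ \#\La\geq2\ \text{ if $(M,g)$ is conformally the round sphere.}
\end{equation}
Then $L_g$ has a positive Green function $G_p\leq C\,d(p,\cdot)^{2-n}$ at every point $p$.

\medskip
\noindent{\em Charts.} For $p\in\La$, let $k(p)$ be the supremum of the integers $k$ such that some metric conformal to $g$ equals $\delta+O(|x|^k)$ in some chart centered at $p$. Normal coordinates give $k(p)\geq2$. We say that $p$ has {\em type A} if $k(p)<a$, {\em type B} if $k(p)=a$ and {\em type C} if $k(p)>a$. We put $k:=k(p)$ for types A and B, and $k:=a+\frac14$ for type C. Thus $0<k<2a$. The set of points of type C is $\La_C$.

After a conformal change and a rescaling, the points of $\La$ have disjoint charts $\{|x|\leq2\}$ in which $g=\exp(h)$, where $h$ is a trace-free symmetric matrix with
\begin{equation}\label{h}
|\partial^jh(x)|\leq C_j\,t^{k-j}\quad\text{whenever }|x|\leq t\leq3 .
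\end{equation}
In particular $dv^g=dx$. For types A and B we have $h=H+O(|x|^{k+1})$, with $H$ a homogeneous polynomial of degree $k$. In a chart we put $\cM:=L_g-\Delta$ and $X_0:=\sum x^j\partial_j$. We fix a cut-off function $\chi$ which equals $1$ for $|x|\leq1$ and is supported in $\{|x|<2\}$.

\medskip
\noindent{\em The Pohozaev identity.} For a function $u$ and a vector field $X$ we set
\[
P(u):=c_n\Big(u^2\Ric_g-2u\nabla^2u+\frac{2n}{n-2}\,du\otimes du\Big)^\circ,\qquad X\!\cdot\! u:=X(u)+\frac{a}{n}(\dv X)\,u .
\]
If $u>0$, then $P(u)=c_nu^2\Ric^\circ_{\tilde g}$ for $\tilde g=u^{4/(n-2)}g$. In particular $P$ vanishes for a bubble and the Euclidean metric. Let $f=L_gu-\kappa'u^q$, with any constant $\kappa'$. The Bianchi identity for $\tilde g$ reads $\dv P(u)=\frac an(u\,df-qf\,du)$. Hence, if $fX$ vanishes on the boundary of a compact domain $\Omega$,
\begin{equation}\label{poho}
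\int_\Omega f\;(X\!\cdot\! u)\,dv^g=\int_\Omega\<P(u),\nabla X\>\,dv^g-\int_{\partial\Omega}P(u)(X,\nu)\,da^g
\end{equation}
(compare \cite{BE,S88}). Note that
\begin{equation}\label{conf}
\<P(u),\nabla X\>\,dv^g=\frac{c_n}{2}\<\Ric^\circ_{\tilde g},\cD X\>_{\tilde g}\,dv^{\tilde g},
\end{equation}
and that in a chart $\cD X=g^{-1}X(g)$ if $X=X_0$ or if $X$ is constant. We define the flux
\[
\Phi_\rho(u):=\int_{|x|=\rho}P(u)(X_0,\nu)\,da^g,
\]
with $\nu$ pointing away from $p$. For the Euclidean metric, a direct computation gives
\begin{equation}\label{neck}
\Phi_\rho(A+B|x|^{2-n})=-a\beta AB .
\end{equation}

\medskip
\noindent{\em The mass.} Let $p$ have type C. Since $L_g(\chi|x|^{2-n})=O(|x|^{k-n})$ away from $p$, we have $G_p=\beta^{-1}|x|^{2-n}(1+O(|x|^k))$, with the corresponding bounds for derivatives. So $G_p^{4/(n-2)}g$ is scalar flat and asymptotically flat of order $k>\frac{n-2}{2}$. By the formula for the ADM mass in terms of the Ricci tensor \cite{He,MT}, the limit
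\[
m(g,p):=-\frac1a\lim_{\rho\to0}\Phi_\rho(G_p)
\]
exists and is a positive multiple of the ADM mass of this metric. If $h=0$ near $p$, it is by \eqref{neck} the constant term of $G_p$, that is, the mass studied in \cite{HH}.

The positive mass theorem states that a complete manifold with one asymptotically flat end of order $>\frac{n-2}{2}$ and with non-negative integrable scalar curvature has non-negative ADM mass, and that the mass vanishes only for Euclidean space. See \cite{SY79,Lee} for $n\leq7$ and for the reduction to harmonic asymptotics, and \cite{SY22,BW} for all dimensions. Therefore $m(g,p)\geq0$, with equality only if $(M,g)$ is conformally the round sphere (see \cite{LP}).

\section{The deficit function of a point}

Let $p$ have type A. For $\theta\in\mR^n$, the metric $g_\theta:=U_{\theta,1}^{4/(n-2)}\delta$ is a unit round metric on $S^n=\mR^n\cup\{\infty\}$. We regard a trace-free symmetric matrix of polynomials of degree at most $k$ as a field of endomorphisms, and so as a symmetric tensor on $(S^n,g_\theta)$. It belongs to the Sobolev space $W^{1,2}$, because $k<a$. Let $\Pi$ be the $L^2$-orthogonal projection onto the trace-free and divergence-free tensors. It is bounded on $W^{1,2}$, and $H-\Pi H$ lies in the range of $\cD$. We put
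\[
Q_\theta(H,H'):=\int_{S^n}\big(\<\nabla\Pi H,\nabla\Pi H'\>+2\<\Pi H,\Pi H'\>\big)\,dv^{g_\theta}.
\]

Let $p$ have type B. We use the flat metric $g_*:=4|x|^{-4}\delta=|dy|^2$, where $y=2x/|x|^2$. In these coordinates $H$ is homogeneous of degree $-k$, and $2<k+1<n$. Convolution with the fundamental solution of $\dv\cD$ thus gives a vector field $Z$, homogeneous of degree $1-k$, such that $T:=H-\cD Z$ is divergence-free.

\begin{definition}\label{def}
The {\em deficit function} $D_p:\mR^n\to\mR$ and the number $d_p$ of a point $p\in\La$ are
\begin{align*}
\text{type A:}\quad&D_p(\theta):=\frac{c_n}{8}\,Q_\theta(H,H),&&d_p:=2k,\\
\text{type B:}\quad&D_p(\theta):=\frac{c_nk}{4}\int_{|y|=1}|\nabla T|^2,&&d_p:=1,\\
\text{type C:}\quad&D_p(\theta):=a(2^a\beta)^2\Big(m(g,p)+\sum_{p'\in\La_C\setminus\{p\}}G_{p'}(p)\Big),&&d_p:=1.
\end{align*}
\end{definition}

\noindent For types B and C this function is constant. We also put $\Gamma:=2^a\beta\sum_{p\in\La_C}G_p$. By \eqref{neck}, at a point of type C we have
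\begin{equation}\label{fluxG}
\lim_{\rho\to0}\Phi_\rho(\Gamma)=-D_p .
\end{equation}

\section{Basic properties of $D_p$}

\begin{proposition}\label{basic}
Let $p\in\La$.
\begin{enumerate}
\item $D_p$ is a positive polynomial of degree less than $2d_p$.
\item The zeros of the vector field
\[
V_p(\theta):=\nabla D_p(\theta)-d_pD_p(\theta)\frac{2\theta}{1+|\theta|^2}
\]
form a bounded set, and $V_p$ has degree $(-1)^n$ on every large ball.
\item Let $p$ have type A, and let $\psi$ be a function on $\mR^n$ with $|\partial^j\psi|\leq C(1+|x|)^{k-j}$ for $j\leq2$. Suppose that the linearization of the scalar curvature at $g_\theta$ vanishes in the direction $(H+\psi)g_\theta$, and let $\dot R$ be the linearization of $\Ric^\circ$ in this direction. Then
\[
\frac{c_n}{2}\int_{\mR^n}\<\dot R,X(H)\>\,dv^{g_\theta}=
\begin{cases}d_pD_p(\theta)&\text{if }X=X_0,\\ \partial_jD_p(\theta)&\text{if }X=\partial_j.\end{cases}
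\]
\item Let $p$ have type B, and let $\psi$ be a $C^2$ function on $\mR^n\setminus\{0\}$ with $|\psi|\leq C|x|^k$. Under the same assumption at $g_*$, we have
\[
\frac{c_n}{2}\int_{1\leq|x|\leq2}\<\dot R,X_0(H)\>\,dv^{g_*}=D_p\log2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)$ For type A we have $Q_\theta(H,H)=Q_0(H(\theta+\cdot),H(\theta+\cdot))$, which is a polynomial in $\theta$ of degree at most $2k$.

Suppose that $p$ has type A or B and that $D_p$ vanishes somewhere. Then $\Pi H=0$ (resp.\ $T=0$), so $H=\cD Z$ on $\mR^n\setminus\{0\}$ for a smooth vector field $Z$. For $n\geq3$, the third derivatives of any vector field $Z$ are linear combinations, with constant coefficients, of the second derivatives of $\cD Z$. So $Z$ is a polynomial, and we may replace it by its homogeneous part of degree $k+1$. The pull-back of $g$ by $x\mapsto x-Z(x)$ is then $(1-\frac2n\dv Z)\delta+O(|x|^{k+1})$. This contradicts the definition of $k(p)$.

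For type C, all terms in $D_p$ are non-negative. If $m(g,p)=0$, then $M$ is conformally the round sphere. In this case $\La=\La_C$ has at least two points by \eqref{hyp}, and the sum is positive.

\medskip\noindent
$(2)$ The field $V_p$ is a positive multiple of $\nabla F$, where $F:=D_p(1+|\theta|^2)^{-d_p}$. By $(1)$, $F$ is a positive rational function which tends to $0$ at infinity. Its critical values form a semi-algebraic set of measure zero, hence a finite set. Let $t>0$ be smaller than all of them. Then $\{F\geq t\}$ is a compact smooth domain which contains all critical points, and it is a deformation retract of $\mR^n$. By the Poincar\'e--Hopf theorem, the outward pointing field $-\nabla F$ has degree $1$ on it.

\medskip\noindent
$(3)$ Since $k<n-2$, the linearized scalar curvature also vanishes across $\infty$ in the sense of distributions. Write $(H+\psi)g_\theta=\Pi H+\cL_Zg_\theta+\psi'g_\theta$. The first two terms do not change the scalar curvature, so $\Delta_{g_\theta}\psi'=n\psi'$. Thus $\psi'g_\theta$ is a Lie derivative of $g_\theta$ as well, and $\dot R=\frac12(\nabla^*\nabla+2)\Pi H$. This tensor is trace-free and divergence-free. The integral converges absolutely, and cutting off $X(H)\in W^{1,2}$ near $\infty$ shows that the left hand side equals $\frac{c_n}{4}Q_\theta(H,X(H))$. We conclude by $X_0(H)=kH$ and by the formula for $Q_\theta$ in the proof of $(1)$.

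\medskip\noindent
$(4)$ Write $(H+\psi)g_*=T+\cL_Zg_*+\psi'g_*$. Now $\psi'$ is harmonic in $y\neq0$ and is $O(|y|^{-k})$ with $0<k<n-2$. So $\psi'=0$ and $\dot R=\frac12\nabla^*\nabla T$. As $2k+2=n$, the function $\<\nabla^*\nabla T,T+\cD Z\>$ differs from $|\nabla T|^2$ by the divergence of a vector field which is homogeneous of degree $1-n$. Such a divergence has integral zero on every annulus, and the claim follows.
\end{proof}

\section{$D_p$ and bubbles}\label{bubbles}

Fix $R\geq1$, and let $\ep>0$ be small. For $p\in\La$ we define $\la=\la_{p,1}$ by
\[
\ep=\la^k\ \text{ (type A)},\qquad \ep=\la^a|\log\la|^{1/2}\ \text{ (type B)},\qquad \ep=\la^a\ \text{ (type C)}.
\]
In all cases
\begin{equation}\label{scales}
\la^k\leq\ep,\qquad\la^a\leq\ep,\qquad|\log\la|\leq C|\log\ep| .
\end{equation}
A {\em configuration of height $K\geq1$} consists, for each $p\in\La$, of points $\theta_{p,1},\dots,\theta_{p,K}\in\mR^n$ of norm at most $R$ and of numbers $\tau_{p,1},\dots,\tau_{p,K-1}\in[R^{-1},R]$. We omit the index $p$ when we work in one chart. The bubbles $U_i:=U_{\la_i\theta_i,\la_i}$ of the configuration are determined inductively by
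\begin{equation}\label{tau}
a\beta\,U_i(0)\,(2\la_{i+1})^a=\tau_i\ep^2 .
\end{equation}
So $(\la_{i+1}/\la_i)^a$ is comparable to $\ep^2$. From now on, all constants and all terms $o(1)$ as $\ep\to0$ may depend on $R$, but {\em they are uniform in $K$, in $i$ and in the configuration.}

Put $X_{i,0}:=X_0$ and $X_{i,j}:=\la_i\partial_j$ for $1\leq j\leq n$. The functions $Z_{i,j}:=X_{i,j}\!\cdot\! U_i$, $0\leq j\leq n$, satisfy $|Z_{i,j}|\leq CU_i$ and solve $\Delta Z=\kappa qU_i^{q-1}Z$. The quotients $Z_{i,j}/U_i$ form a basis of the first spherical harmonics of the round metric defined by $U_i$. We choose smooth functions $\zeta_{i,j}$, supported in $\{\la_i<|x|<2\la_i\}$, with
\[
\int\zeta_{i,j}Z_{i,l}\,dx=\delta_{jl}.
\]
We take them of the form $\la_i^{-a-2}\zeta_j(\theta_i,x/\la_i)$, with $\zeta_j$ smooth.

Let $r:=(|x|^2+\la_K^2)^{1/2}$ in the charts and $r:=1$ elsewhere. Fix $\alpha:=\min(\frac12,q-1)$ and $\gamma:=\min(\frac14,\frac1a)$. Let $|v|_j(x)$ be the $C^{j,\alpha}$ norm of $v$ on the $g$-ball of radius $r(x)/4$ around $x$, computed with the metric $r(x)^{-2}g$. We measure functions and right hand sides by
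\[
\<v\>:=r^a|v|_2,\qquad[v]:=r^{a+2}|v|_0 .
\]
These are functions on $M$. By \eqref{h} we have $[\cM v]\leq Cr^k\<v\>$.

The next theorem identifies $D_p$ with the force on a single bubble.

\begin{theorem}\label{one}
Let $K=1$ and let $\ep$ be small. There are a smooth function $u_0>0$ on $M$ and numbers $c^0_{p,j}$, depending continuously on the configuration, such that
\[
L_gu_0=\kappa u_0^q+\sum_{p,j}c^0_{p,j}\zeta_{p,1,j}\qquad\text{and}\qquad\Big\<u_0-\sum_p\chi U_{p,1}\Big\>\leq C\ep .
\]
As $\ep\to0$ we have $u_0/\ep\to\Gamma$ in $C^2_{\rm loc}(M\setminus\La)$ and, for $1\leq j\leq n$,
\[
c^0_{p,0}=\ep^2\big(d_pD_p(\theta_{p,1})+o(1)\big),\qquad c^0_{p,j}=\ep^2\big(\partial_jD_p(\theta_{p,1})+o(1)\big).
\]
\end{theorem}

\subsection{Construction of $u_0$}
In a chart, we drop the index $1$ and put
\[
e:=\la^ar^{k-a},\qquad w:=e+\ep r^\gamma .
\]
Outside the charts we put $w:=\ep$. By \eqref{scales} we have $w\leq C\ep$. The function $W:=\sum_p\chi U_p$ satisfies $[L_gW-\kappa W^q]\leq Cw$, since $\<U\>\leq C(\la/r)^a$. As $|k-a|<a$ and $\gamma<a$, Lemma~\ref{reduction} applies. It gives $u_0=W+\phi$ and $c^0$, with $\<\phi\>\leq Cw$.

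To prove the limits it suffices to consider sequences $\ep\to0$ along which the points $\theta_p$ converge, and we may pass to subsequences. Any local limit of $u_0/\ep$ is annihilated by $L_g$ on $M\setminus\La$. It is $2^a|x|^{2-n}+O(|x|^{\gamma-a})$ near a point of type C and $O(|x|^{\gamma-a})$ near the other points. Singularities of order $o(|x|^{2-n})$ are removable, so the limit is $\Gamma$.

\subsection{Computation of $c^0$}
Fix $p$ and let $X=X_{1,j}$. By \eqref{poho},
\[
I_j:=\int\<P(u_0),\nabla(\chi X)\>\,dv^g=c^0_{p,j}+O\big(\ep\max_l|c^0_{p,l}|\big).
\]
Since $P$ vanishes for $U$ and $\delta$, we have $r^n|P(u_0)|\leq C((\la/r)^aw+w^2)$. Moreover $|\cD(\chi X)|\leq Cr^k$. Hence
\begin{equation}\label{major}
|\<P(u_0),\nabla(\chi X)\>|\leq Cr^{-n}\big(e^2+\ep er^\gamma+\ep^2r^k\big),
\end{equation}
and for $j\geq1$ there is an extra factor $\la/r$ on the right. In each of the three types, the right hand side has integral $O(\ep^2)$. So $c^0=O(\ep^2)$, and it remains to find the limit of $\ep^{-2}I_j$.

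\medskip\noindent{\em Type C.}
The right hand side of \eqref{major} is at most $C\ep^2|x|^{1/4-n}$. By dominated convergence, $\ep^{-2}I_j\to0$ for $j\geq1$. In the same way, by \eqref{poho} and \eqref{fluxG},
\[
\ep^{-2}I_0\to\int\<P(\Gamma),\nabla(\chi X_0)\>\,dv^g=-\lim_{\rho\to0}\Phi_\rho(\Gamma)=D_p .
\]

\medskip
For types A and B, the function $\Gamma$ is smooth in the chart and $L_g\Gamma=0$ there. So $\int\<P(\Gamma),\nabla(\chi X_0)\>\,dv^g=0$. For fixed small $t>0$, the region $\{|x|\geq t\}$ therefore contributes $\ep^2(o(1)+O(t))$ to $I_j$. We also have $\int r^{-n}\ep er^\gamma\,dx=o(\ep^2)$. By \eqref{major}, a subset $S$ of $\{|x|\leq t\}$ thus contributes at most
\begin{equation}\label{rest}
C\int_Sr^{-n}e^2\,dx+\ep^2\big(o(1)+O(t)\big).
\end{equation}
We let $t\to0$ at the end of each of the following arguments.

\medskip\noindent{\em Type A.}
The functions $\ep^{-1}\la^a\phi(\la\,\cdot)$ subconverge in $C^2_{\rm loc}(\mR^n)$. The derivatives of order $j\leq2$ of the limit are $O((1+|x|)^{k-2a-j})$. So the pull-back of $u_0^{4/(n-2)}g$ by $x\mapsto\la x$ is
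\[
g_\theta+\ep(H+\psi)g_\theta+o(\ep)
\]
in $C^2_{\rm loc}$, where $\psi$ has the growth required in Proposition~\ref{basic}\,(3). Its scalar curvature is $n(n-1)+O(\ep^2)$, because $c^0=O(\ep^2)$. Thus the proposition applies. By \eqref{conf}, the contribution of $\{|x|\leq b\la\}$ to $\ep^{-2}I_j$ converges to the integral of Proposition~\ref{basic}\,(3), restricted to $\{|x|\leq b\}$. For $S=\{b\la\leq|x|\leq t\}$, the first term of \eqref{rest} is at most $Cb^{2(k-a)}\ep^2$. Letting $b\to\infty$ gives the claim.

\medskip\noindent{\em Type B.}
Here $e=\la^a$ and $\ep^2=\la^{2a}|\log\la|$. The extra factor in \eqref{major} gives $I_j=o(\ep^2)$ for $j\geq1$. For $I_0$, fix a small $\eta>0$ and consider any sequence $\rho\in[\la^{1-\eta},\la^\eta]$. We write
\[
\rho^{2a}\la^{-a}u_0(\rho x)=U_\rho(x)+\rho^k\phi_\rho(x),\qquad U_\rho(x):=\rho^{2a}\la^{-a}U(\rho x).
\]
Then $U_\rho\to2^a|x|^{2-n}$. Since $\ep\rho^\gamma=o(\la^a)$, the functions $\phi_\rho$ subconverge in $C^2_{\rm loc}(\mR^n\setminus\{0\})$ to a function which is $O(|x|^{-a})$. The rescaled metric is $\delta+\rho^kH+o(\rho^k)$. Multiplied by $(U_\rho+\rho^k\phi_\rho)^{4/(n-2)}$, it has the same constant scalar curvature as the Einstein metric $U_\rho^{4/(n-2)}\delta$, and the latter tends to $g_*$. So Proposition~\ref{basic}\,(4) applies to the limit of the difference quotients. By \eqref{conf}, the annulus $\{\rho\leq|x|\leq2\rho\}$ contributes $\la^{2a}(D_p\log2+o(1))$ to $I_0$, uniformly in $\rho$.

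Adding up, the region $\{\la^{1-\eta}\leq|x|\leq\la^\eta\}$ contributes $\ep^2((1-2\eta)D_p+o(1))$. On the rest of $\{|x|\leq t\}$, the first term of \eqref{rest} is at most $(C\eta+o(1))\ep^2$. Letting $\eta\to0$ finishes the proof of Theorem~\ref{one}. \qed

\section{Application to the singular Yamabe problem}

\begin{theorem}\label{main}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq3$, and let $\La\subset M$ be finite and non-empty.

\smallskip
1. There is a complete metric on $M\setminus\La$ which is conformal to $g$ and has constant positive scalar curvature if and only if \eqref{hyp} holds.

\smallskip
2. If \eqref{hyp} holds, then for every small $\ep>0$ equation \eqref{yamabe} has a positive solution $u_\ep$ with
\[
C^{-1}\ep\leq|x|^{a}\,u_\ep\leq C
\]
in a punctured neighborhood of each point of $\La$. As $\ep\to0$ we have $u_\ep/\ep\to\Gamma$ in $C^2_{\rm loc}(M\setminus\La)$.
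\end{theorem}

\noindent In particular there are infinitely many solutions, and their ends are bi-Lipschitz to half-cylinders. For a single flat point we obtain the following.

\begin{corollary}\label{cor}
Suppose that $Y(g)>0$, that $g$ is flat near $p$, and that $(M,g)$ is not conformally the round sphere. Then for all small $t>0$ there are complete solutions $v_t$ of \eqref{yamabe} on $M\setminus\{p\}$ with $v_t/t\to G_p$ as $t\to0$. Their Pohozaev invariant $\Phi_\rho(v_t)$ does not depend on the small radius $\rho$, and it equals
\[
-\frac{n-2}{2}\,m(g,p)\,t^2\,(1+o(1)).
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor}]
After rescaling $g$ we can use a Euclidean chart. Take $v_t=u_\ep$ with $t=2^a\beta\ep$. Since $\cD X_0=0$, the flux is independent of $\rho$ by \eqref{poho}. For fixed $\rho$ we have $t^{-2}\Phi_\rho(v_t)\to\Phi_\rho(G_p)=-a\,m(g,p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
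The necessity of \eqref{hyp} is well known. If $u>0$ solves \eqref{yamabe}, then $\int\varphi L_g\varphi\geq\kappa\int u^{q-1}\varphi^2$ for all $\varphi\in C_c^\infty(M\setminus\La)$. These functions are dense in $W^{1,2}(M)$. So the first eigenvalue of $L_g$ is positive, that is, $Y(g)>0$. On the sphere with one point removed, every positive solution is a bubble by \cite{CGS}, and its metric is not complete.

It remains to prove the second statement, which implies the sufficiency. Consider a configuration of height $K\geq2$. Let $u_0$ be the function given by Theorem~\ref{one} for the points $\theta_{p,1}$. In each chart we put $B_1:=u_0$ and $B_i:=\chi U_i$ for $i\geq2$, and we define
\[
W:=u_0+\sum_p\sum_{i=2}^KB_{p,i}.
\]
Let $\rho_i:=\sqrt{\la_i\la_{i+1}}$ for $1\leq i<K$, and let $\rho_0:=2$ and $\rho_K:=0$. On $A_i:=\{\rho_i\leq|x|\leq\rho_{i-1}\}$ we put $\mu:=\min(r/\la_i,\la_i/r)$. We call the union of the balls $\{|x|\leq\la_1\}$ the {\em inner region}, and its complement the {\em outer region}. On the part of $A_i$ in the inner region, \eqref{tau} and Theorem~\ref{one} give
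\begin{equation}\label{inner}
\mu^a\geq C^{-1}\ep,\qquad\<B_i\>\leq C\mu^a,\qquad\<B_i-U_i\>\leq C\ep\mu^a,\qquad\sum_{l\neq i}\<B_l\>\leq C\ep^2\mu^{-a}.
\end{equation}
On the outer region we have $\sum_{l\geq2}\<B_l\>\leq C\ep^2$. Finally, by \eqref{scales},
\begin{equation}\label{second}
\la_2^k+\la_2^a\leq C\ep^{1+\gamma}.
\end{equation}

\begin{step}\label{s1}
There are a smooth function $u>0$ and numbers $c_{p,i,j}$, depending continuously on the configuration, such that
\[
L_gu=\kappa u^q+\sum c_{p,i,j}\zeta_{p,i,j}\qquad\text{and}\qquad\<u-W\>\leq C\ep^{1+\gamma}.
\]
\end{step}

We have
\[
L_gW-\kappa W^q-\sum c^0_{p,j}\zeta_{p,1,j}=\sum_{i\geq2}(L_gB_i-\kappa B_i^q)-\kappa\Big(W^q-\sum_{i\geq1}B_i^q\Big).
\]
Since $\sum_{i\geq2}\<U_i\>\leq C\min(1,(\la_2/r)^a)$, the first sum has size $[\,\cdot\,]\leq C(\la_2^k+\la_2^a)$. For the second term we use, on $A_i$,
\[
[W^q-B_i^q]+\sum_{l\neq i}[B_l^q]\leq C\Big(\sum_l\<B_l\>\Big)^{q-1}\sum_{l\neq i}\<B_l\>.
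\]
This is at most $C\ep^2\mu^{2-a}\leq C\ep^{1+\gamma}$ in the inner region, and at most $C\ep^2$ in the outer region. Lemma~\ref{reduction}, with the constant weight $w=\ep^{1+\gamma}$, proves Step~\ref{s1}.

\medskip
We record two consequences. First, $v:=u-B_i$ satisfies on $A_i$
\begin{equation}\label{v}
\<v\>\leq C(\ep^2\mu^{-a}+\ep^{1+\gamma})\ \text{ in the inner region},\qquad\<v\>\leq C\ep^{1+\gamma}\ \text{ in the outer region}.
\end{equation}
Second, let $1\leq i<K$. Near the sphere $|x|=\rho_i$, the functions $U_i(0)$ and $(2\la_{i+1})^a|x|^{2-n}$ are both comparable to $\ep\rho_i^{-a}$, and
\begin{equation}\label{atneck}
\<B_i-U_i(0)\>=o(\ep),\qquad\big\<u-B_i-(2\la_{i+1})^a|x|^{2-n}\big\>=o(\ep).
\end{equation}

\begin{step}\label{s2}
For $1\leq j\leq n$ and $2\leq i<K$ we have
\begin{align*}
\ep^{-2}c_{1,0}&=d_pD_p(\theta_1)-\tau_1+o(1),\\
\ep^{-2}c_{1,j}&=\partial_jD_p(\theta_1)-\tau_1\frac{2\theta_1^j}{1+|\theta_1|^2}+o(1),\\
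\ep^{-2}c_{i,j}&=-\tau_i\frac{2\theta_i^j}{1+|\theta_i|^2}+o(1).
\end{align*}
\end{step}

Let $(i,j)$ be one of these pairs of indices. Put $U:=U_i$, $B:=B_i$ and $Z:=Z_{i,j}$. On $A_i$ we have
\begin{align}
\sum_lc_{i,l}\zeta_{i,l}={}&(L_gB-\kappa B^q)+(\Delta v-\kappa qU^{q-1}v)\nonumber\\
&+\cM v-\kappa(u^q-B^q-qU^{q-1}v).\label{split}
\end{align}
We multiply by $\chi Z$ and integrate over $A_i$. The left hand side gives $c_{i,j}$.

\smallskip
{\em The last two terms.} We have $r^n|Z\,\cM v|\leq Cr^k\mu^a\<v\>$. In the inner region $r^k\leq C\ep$, and in the outer region $r^k\mu^a\leq C\ep$. By \eqref{v}, this term is $O(\ep^{2+\gamma})$. For $y\geq0$ we have the elementary inequality $U\,|y^{q-1}-U^{q-1}|\leq C|y-U|(U+y)^{q-1}$. Together with $|Z|\leq CU$, it gives
\[
r^n\big|Z\,(u^q-B^q-qU^{q-1}v)\big|\leq C\<v\>\big(\<v\>+\<B-U\>\big)\big(\<U\>+\<v\>+\<B-U\>\big)^{q-1}.
\]
In the inner region the last factor is at most $C\mu^2$, and $\ep^4\mu^{2-2a}\leq C\ep^{2+\gamma}$. In the outer region $\<B-U\>\leq C\ep$. By \eqref{inner} and \eqref{v}, this term is $O(\ep^{2+\gamma})$ too. Since $\int_{A_i}r^{-n}dx\leq C|\log\ep|$, both terms contribute $o(\ep^2)$.

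\smallskip
{\em The first term.} For $i=1$ it contributes $c^0_{p,j}$, which is known from Theorem~\ref{one}. For $i\geq2$ it contributes $\int_{A_i}Z\,\cM U\,dx$. To estimate this, we apply \eqref{poho} to $U$ and to the field $X_{i,j}$, cut off between $|x|=\rho_{i-1}$ and $|x|=2\rho_{i-1}$. With $t:=|x|+\la_i$ we have
\[
U|\cM U|+|P(U)|\leq Ct^{k-2}U^2,\qquad|\cD X_{i,j}|\leq Ct^k .
\]
So the cut-off region and the ball $\{|x|\leq\rho_i\}$ give errors $O(\rho_{i-1}^k\ep^2)=o(\ep^2)$. By \eqref{second}, the remaining integral is at most
\[
C\int_{|x|\leq\rho_{i-1}}t^{2k-2}U^2\,dx\leq C(\la_i^k+\la_i^a)^2|\log\ep|=o(\ep^2).
\]

\smallskip
{\em The second term.} As $\Delta Z=\kappa qU^{q-1}Z$, Green's formula leaves only boundary terms and, for $i=1$, terms involving $d\chi$. The latter are $O(\la_1^a\ep^{1+\gamma})=o(\ep^2)$. For $i\geq2$ we have $j\geq1$. Then $\<Z\>\leq C\ep\la_i/\rho_{i-1}$ and $\<v\>\leq C\ep$ on $|x|=\rho_{i-1}$, so this sphere contributes $o(\ep^2)$. By \eqref{atneck} and \eqref{tau}, the inner sphere contributes
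\[
\int_{|x|=\rho_i}(Z\,\partial_\nu v-v\,\partial_\nu Z)=-\beta(2\la_{i+1})^aZ(0)+o(\ep^2)=-\tau_i\ep^2\frac{Z(0)}{aU(0)}+o(\ep^2),
\]
where $\nu=x/|x|$. The quotient $Z(0)/(aU(0))$ equals $1$ for $j=0$ and $2\theta_i^j/(1+|\theta_i|^2)$ for $j\geq1$. This proves Step~\ref{s2}.

\medskip
The same computation would give $\ep^{-2}c_{i,0}=\tau_{i-1}-\tau_i+o(1)$, but these errors could add up along the chain. We use a conservation law instead. For $2\leq l<K$ and $1\leq i<K$ we put
\[
b_l:=\sum_jc_{l,j}\int\zeta_{l,j}\,(X_0\!\cdot\! u)\,dx=c_{l,0}+o(1)\max_j|c_{l,j}|,\qquad\sigma_i:=c_{1,0}+\sum_{l=2}^ib_l .
\]

\begin{step}\label{s3}
For $1\leq i<K$ we have $\ep^{-2}\sigma_i=d_pD_p(\theta_1)-\tau_i+o(1)$.
\end{step}

By \eqref{poho},
\[
\sum_{l=2}^ib_l=\int_{\rho_i\leq|x|\leq\rho_1}\<P(u),\nabla X_0\>\,dv^g-\Phi_{\rho_1}(u)+\Phi_{\rho_i}(u).
\]
On $A_l$ with $l\geq2$, the estimates \eqref{inner}, \eqref{second} and \eqref{v} give
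\[
r^n|P(u)|\leq C\big(r^k\mu^{2a}+\mu^a\<v\>+\<v\>^2\big)\leq C\ep^{1+\gamma}.
\]
Since $|\cD X_0|\leq Cr^k$, the integral is at most $C\ep^{1+\gamma}\rho_1^k\leq C\ep^{2+\gamma}$, for every $i$. By \eqref{atneck}, \eqref{neck} and \eqref{tau} we have $\Phi_{\rho_i}(u)=-\ep^2(\tau_i+o(1))$. Adding the formula for $c_{1,0}$ proves Step~\ref{s3}.

\begin{step}\label{s4}
For a suitable $R$, all small $\ep$ and all $K\geq2$, there is a configuration such that $c_{p,i,j}=0$ whenever $i<K$.
\end{step}

By Proposition~\ref{basic}\,(2), there is $R_0$ such that the zeros of all the fields $V_p$ lie in $\{|\theta|<R_0\}$. By Proposition~\ref{basic}\,(1), there is an interval $[\tau_-,\tau_+]\subset(0,\infty)$ whose interior contains $d_pD_p(\theta)$ for all $p$ and all $|\theta|\leq R_0$. We fix $R\geq\max(1,R_0,\tau_+,1/\tau_-)$. Let $\Omega$ be the set of configurations which satisfy, at each $p$,
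\[
|\theta_1|\leq R_0,\qquad|\theta_i|\leq1\ \ (2\leq i<K),\qquad\theta_K=0,\qquad\tau_i\in[\tau_-,\tau_+]\ \ (1\leq i<K).
\]
On $\Omega$ we consider the continuous map $F$ whose components are $\ep^{-2}\sigma_{p,i}$ and $\ep^{-2}c_{p,i,j}$, for $p\in\La$, $1\leq i<K$ and $1\leq j\leq n$. By Steps~\ref{s2} and~\ref{s3}, each component differs by $o(1)$ from the corresponding component of the map $F_0$ given by
\[
d_pD_p(\theta_1)-\tau_i\ \ (i\geq1),\qquad\nabla D_p(\theta_1)-\frac{2\tau_1\theta_1}{1+|\theta_1|^2},\qquad-\frac{2\tau_i\theta_i}{1+|\theta_i|^2}\ \ (i\geq2).
\]

On $\partial\Omega$ the maximum norm of $F_0$ has a positive lower bound which does not depend on $K$. Indeed, on a face $\tau_i=\tau_\pm$ we use the first expression, and on a face $|\theta_i|=1$ with $i\geq2$ we use the third. On a face $|\theta_1|=R_0$, the second expression and the first one with $i=1$ have no common zero, because $V_p\neq0$ there. So $F$ and $F_0$ have the same degree once $\ep$ is below a threshold which is independent of $K$.

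We now deform $F_0$ linearly, in three stages. We replace $\tau_1$ by $d_pD_p(\theta_1)$ in the second expression, then $d_pD_p(\theta_1)$ by $\frac12(\tau_-+\tau_+)$ in the first, and then $\tau_i$ by $1$ in the third. No zero appears on $\partial\Omega$. The result is a product of the fields $V_p$ and of maps of degree $\pm1$. By Proposition~\ref{basic}\,(2) the degree is $\pm1$, so $F$ has a zero.

At this zero we have $c_{i,j}=0$ for $j\geq1$ and $i<K$. We also have $c_{1,0}=0$, and $b_l=0$ for $2\leq l<K$. Since now $b_l=(1+o(1))c_{l,0}$, Step~\ref{s4} follows.

\begin{step}
Conclusion.
\end{step}

Fix a small $\ep$, and let $u_K$ be the function of Step~\ref{s1} for the configuration of Step~\ref{s4}. It solves \eqref{yamabe} outside the balls $\{|x|\leq2\la_K\}$, and $\la_K\to0$ as $K\to\infty$. We have $\<u_K\>\leq C$. On $\{|x|\leq\rho_1\}$ we have $r^aW\geq C^{-1}\ep$, and hence $r^au_K\geq C^{-1}\ep$ by Step~\ref{s1}, with a larger constant. The radius $\rho_1$ has a positive lower bound which does not depend on $K$.

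A subsequence of $(u_K)$ therefore converges in $C^2_{\rm loc}(M\setminus\La)$ to a solution $u_\ep\geq0$ of \eqref{yamabe} with $C^{-1}\ep\leq|x|^au_\ep\leq C$ near $\La$. By the strong maximum principle $u_\ep$ is positive, and so it is smooth. Near each point of $\La$, the metric $u_\ep^{4/(n-2)}g$ is bi-Lipschitz to the cylindrical metric $|x|^{-2}\delta$. Hence it is complete. On compact subsets of $M\setminus\La$ we have $u_K-u_0=O(\ep^{1+\gamma})$ in $C^2$, uniformly in $K$. So $u_\ep/\ep\to\Gamma$ by Theorem~\ref{one}.
\end{proof}

\begin{appendix}

\section{A lemma on the projected equation}

We use the notation of Section~\ref{bubbles}. The following lemma is a Lyapunov--Schmidt reduction of the usual kind. We include the proof because its constants must not depend on $K$.

Fix $b\in(0,a)$ and $C_0\geq1$. A positive function $w\leq C_0\ep$ on $M$ is called a {\em weight} if it has the following two properties. It is constant outside the charts, and it is within a factor $C_0$ of this constant on the annuli $\{1\leq|x|\leq2\}$. For $x,x'$ in the same chart,
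\[
w(x)\leq C_0\max\Big(\frac{r(x)}{r(x')},\frac{r(x')}{r(x)}\Big)^{b}w(x').
\]

\begin{lemma}\label{reduction}
Consider a configuration of any height and a weight $w$. Let $W\geq0$ be a smooth function and let $f_0$ be a linear combination of the functions $\zeta_{p,i,j}$. Assume that
\[
\Big\<W-\sum\chi U_{p,i}\Big\>\leq C_0\ep\qquad\text{and}\qquad[L_gW-\kappa W^q-f_0]\leq C_0w .
\]
If $\ep$ is small, there are a smooth function $u>0$ and numbers $c_{p,i,j}$ such that
\[
L_gu=\kappa u^q+\sum c_{p,i,j}\zeta_{p,i,j}\qquad\text{and}\qquad\<u-W\>\leq Cw .
\]
The constant $C$ and the threshold for $\ep$ do not depend on $K$. If $W$ and $f_0$ depend continuously on the configuration, then so do $u\in C^2(M)$ and $c$.
\end{lemma}

\begin{proof}
Put $\|\phi\|:=\sup r^a|\phi|/w$ and $\|f\|':=\sup r^{a+2}|f|/w$. Put also $\|c\|:=\max|c_{p,i,j}|/w_{p,i}$, where $w_{p,i}$ is a value of $w$ on the sphere $|x|=\la_{p,i}$. We split the Green integral into dyadic annuli in $r$. Since $G_p\leq Cd(p,\cdot)^{2-n}$ and $b<a$, the resulting series are geometric, and we get
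\begin{equation}\label{green}
\|L_g^{-1}f\|\leq C\|f\|' .
\end{equation}
We claim that every solution of
\begin{equation}\label{lin}
L_g\phi-\kappa qW^{q-1}\phi=f+\sum c_{p,i,j}\zeta_{p,i,j},\qquad\int\phi\,\zeta_{p,i,j}\,dx=0\ \text{ for all }p,i,j,
\end{equation}
satisfies $\|\phi\|+\|c\|\leq C\|f\|'$.

If not, there is a sequence with $\ep\to0$, $\|\phi\|+\|c\|=1$ and $\|f\|'\to0$. Choose any bubble $(p,i)$ in each configuration. A subsequence of $\la_i^aw_i^{-1}\phi(\la_i\,\cdot)$ converges locally uniformly on $\mR^n\setminus\{0\}$, and on $\mR^n$ if $i=K$. The limit satisfies
\[
\Delta\phi_\infty-\kappa qU^{q-1}\phi_\infty=\sum_jc_j\zeta_j,\qquad|\phi_\infty|\leq C|x|^{-a}\max(|x|,|x|^{-1})^b,
\]
where $U$ is a bubble and $c_j=\lim c_{i,j}/w_i$. On the round sphere defined by $U$, the singularities of $\phi_\infty/U$ at $0$ and at $\infty$ are removable, because $a+b<n-2$. Testing with the first spherical harmonics $Z_j/U$ gives $c_j=0$. Then $\phi_\infty$ is a linear combination of the $Z_j$, and it vanishes by the orthogonality conditions.

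As the bubbles were arbitrary, we conclude that $\|c\|\to0$. We also conclude that, for each $t>1$, $r^a\phi/w\to0$ uniformly on the union of the sets $\{t^{-1}\leq r/\la_{p,i}\leq t\}$. Outside this union we have $r^2W^{q-1}\leq Ct^{-2}+o(1)$. By \eqref{green} we get $\|\phi\|\leq Ct^{-2}+o(1)$, which is a contradiction for large $t$. This proves the claim. Since \eqref{lin} is a Fredholm problem of index zero on a closed manifold, it is uniquely solvable for every bounded $f$.

We now solve \eqref{lin} with
\[
f=-(L_gW-\kappa W^q-f_0)+\kappa\big((W+\phi)_+^q-W^q-qW^{q-1}\phi\big).
\]
On a ball $\|\phi\|\leq C_1$, the second summand has Lipschitz constant $O(\ep^{\min(1,q-1)})$ from $\|\cdot\|$ to $\|\cdot\|'$, because $r^aW\leq C$ and $w\leq C_0\ep$. The contraction principle gives a solution with $\|\phi\|+\|c\|\leq C$, which depends continuously on the data. Local $L^s$ estimates give $r^{a+1}|\nabla\phi|\leq Cw$. We can write
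\[
(W+\phi)_+^q-W^q=\phi\int_0^1q(W+s\phi)_+^{q-1}\,ds,
\]
and $r^2$ times this integral is bounded in the scaled $C^{0,\alpha}$ norm. Schauder estimates then give $\<\phi\>\leq Cw$.

The function $u:=W+\phi$ solves the required equation with $u_+^q$ in place of $u^q$, after the coefficients of $f_0$ are added to $c$. On the supports of the $\zeta_{p,i,j}$ we have $r^aW\geq C^{-1}$, so $u$ is positive there. Testing the equation with the negative part of $u$ and using $Y(g)>0$ gives $u\geq0$. By the strong maximum principle $u$ is positive, and hence it is smooth.
\end{proof}

\end{appendix}

\end{document}
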